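# Savin's theorem for elliptic systems, and interfaces in binary Bose–Einstein condensates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Savin's theorem to vector-valued phase transitions. If a double-well potential has a unique minimal heteroclinic, and either the potential is analytic or the heteroclinic is nondegenerate, then every bounded entire minimizer in dimension $n\le7$ is one-dimensional. The same holds in every dimension for minimizers with a flat blow-down. We also prove uniform $C^{1,\alpha}$ regularity of diffuse interfaces. For the two-component Gross–Pitaevskii system this gives De Giorgi's conjecture, with pointwise limits, up to dimension 8, and regularity of the interfaces of ground states.

## 1. Introduction

Goldman and Merlet [GM], following [AR, GR], showed that segregated binary condensates converge to solutions of isoperimetric problems. This convergence is in $L^1$. It does not say whether the true interface is a single regular curve, or whether it looks like the one-dimensional domain wall. At the scale of the interface, this is De Giorgi's question for the system
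$$
\Delta\eta_1=\eta_1(\eta_1^2+K\eta_2^2-1),\qquad \lambda^2\Delta\eta_2=\eta_2(\eta_2^2+K\eta_1^2-1),\tag{GP}
$$
where $K>1$ and $\lambda>0$. Its energy density is $|\nabla\eta_1|^2+\lambda^2|\nabla\eta_2|^2+W_K(\eta)$, with
$$W_K(\eta)=\tfrac12(|\eta|^2-1)^2+(K-1)\eta_1^2\eta_2^2 .$$

### Previous results

For the scalar Allen–Cahn equation, Savin [Sa] proved one-dimensional symmetry of minimizers for $n\le7$, and of monotone solutions with pointwise limits for $n\le8$. Wang [W1] gave another proof, and a recent preprint [O] removes the limit assumption. For uniform regularity of scalar interfaces see [CC, W1]. The scalar theory relies on the maximum principle or on Modica's inequality. Neither is available for general systems; see [Be].

For systems, the best results I know are the following.

- Minimizers converge to minimal partitions [Ba], and they satisfy density estimates [AFS].
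- In dimension 2, Fusco [Fu] classified minimizers whose interface lies in a strip, assuming nondegenerate heteroclinics. Geng [Ge] classified planar minimizers for a model triple-well potential. Rigidity under a reflection symmetry is studied in [AF].
- Monotone solutions of certain ordered systems are one-dimensional for $n\le3$ [FG, WZ].
- For (GP) with $\lambda=1$, Farina, Sciunzi and Soave [FSS] proved symmetry in all dimensions when the limits as $x_n\to\pm\infty$ are *uniform*.
- For the different system $\Delta u=uv^2$, $\Delta v=vu^2$, Wang [W2] proved symmetry of minimizers of linear growth.

### New results

Throughout, $n\ge2$ and $W\in C^3(\mathbb R^m;[0,\infty))$ has a finite zero set $A$, with $D^2W>0$ on $A$ and $\liminf_{|p|\to\infty}W(p)>0$. Put
$$e(u)=\tfrac12|\nabla u|^2+W(u),\qquad E(u;U)=\int_Ue(u).$$
A *minimizer* is a bounded map that minimizes $E$ under bounded, compactly supported $H^1$ perturbations.

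Let $d_W$ be the distance on $\mathbb R^m$ with line element $\sqrt{2W}\,|dp|$. Fix distinct $a_\pm\in A$ and set $\sigma=d_W(a_-,a_+)$. This is the infimum of $J(v)=\int_{\mathbb R}\frac12|v'|^2+W(v)$ over curves with $v(\pm\infty)=a_\pm$. We assume:

- **(H1)** $\sigma<d_W(a_-,a)+d_W(a,a_+)$ for every other well $a$. This is void for a double well.
- **(H2)** The infimum is attained by exactly one curve $\gamma$, up to translation.
- **(H3)** Either $W$ is real analytic, or the $L^2$ kernel of $\mathcal L=-\partial_t^2+D^2W(\gamma)$ is $\mathbb R\gamma'$.

A *planar wall* is a map $\gamma(x\cdot\nu-s)$ with $|\nu|=1$. We write $a^\nu$ for the map equal to $a_\pm$ on $\{\pm x\cdot\nu>0\}$.

**Theorem A.** *Assume (H1)–(H3), and let $u:\mathbb R^n\to\mathbb R^m$ be a minimizer.*

1. *If $u(R_k\,\cdot)\to a^\nu$ in $L^1_{loc}$ for some $R_k\to\infty$, then $u$ is a planar wall.*
2. *If $n\le7$ and $\overline{u(\mathbb R^n)}\cap A\subset\{a_-,a_+\}$, then $u$ is constant or a planar wall.*

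**Theorem B.** *Assume (H1)–(H3). Let $u_\varepsilon$ be uniformly bounded local minimizers of $\int\frac\varepsilon2|\nabla u|^2+\frac1\varepsilon W(u)$ in $\Omega\subset\mathbb R^n$, or more generally an almost minimizing family (Section 6). Suppose $u_\varepsilon\to a_+1_F+a_-1_{\Omega\setminus F}$ in $L^1_{loc}$, where $F$ has $C^1$ boundary $\Sigma$ in $\Omega$. Let $\Phi\in C^2(\mathbb R^m)$ be nonzero on $A$, with $\Phi(a_-)<0<\Phi(a_+)$ and $(\Phi\circ\gamma)'>0$ wherever $\Phi\circ\gamma=0$.*

*Then $\Sigma_\varepsilon=\{\Phi(u_\varepsilon)=0\}$ converges to $\Sigma$ locally in $C^1$. Near each point of $\Sigma$, for small $\varepsilon$, it is a single graph with $C^{1,\alpha}$ norm bounded independently of $\varepsilon$, where $\alpha=\alpha(n,W)>0$.*

**Theorem C.** *Let $K>1$ and $\lambda>0$.*

1. *For $n\le7$, every bounded entire minimizer for (GP) with $\eta_1,\eta_2\ge0$ is constant or one-dimensional.*
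2. *For $n\le8$, let $\eta$ solve (GP) in $\mathbb R^n$ with $\partial_n\eta_1>0>\partial_n\eta_2$. Suppose that for each $y\in\mathbb R^{n-1}$, $\eta(y,x_n)$ tends to $(0,1)$ as $x_n\to-\infty$ and to $(1,0)$ as $x_n\to+\infty$. Then $\eta$ is one-dimensional.*

The last result concerns the two sharp-interface regimes of [GM]. In both, $K>1$ and the masses $\int\eta_i^2=\alpha_i>0$ are prescribed.

- *Box.* Here $\Omega\subset\mathbb R^2$ is a bounded connected Lipschitz domain, $\alpha_1+\alpha_2=|\Omega|$, and $0<\lambda\le1$. The energy is
$$\int_\Omega\varepsilon(|\nabla\eta_1|^2+\lambda^2|\nabla\eta_2|^2)+\varepsilon^{-1}W_K(\eta).$$
- *Trap.* Here $\xi\ge0$ and $\Omega$ is the open Thomas–Fermi disc. The energy is
$$\int_{\mathbb R^2}\varepsilon|\nabla\eta|^2+\varepsilon^{-1}\Big(\tfrac12\eta_1^4+\tfrac{1+\varepsilon\xi}2\eta_2^4+K\eta_1^2\eta_2^2+|x|^2|\eta|^2\Big).$$

By [GM, GR], nonnegative ground states $\eta^\varepsilon$ segregate along a subsequence into $F$ and $\Omega\setminus F$. The set $F$ solves an isoperimetric problem, and $\Sigma=\partial F\cap\Omega$ is smooth and nonempty.

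**Theorem D.** *In both models, along this subsequence, the interfaces $\{\eta^\varepsilon_1=\eta^\varepsilon_2\}\cap\Omega$ satisfy the conclusion of Theorem B.*

**Sharpness.** For $\lambda=1$ and $K=3$, the energy splits into Allen–Cahn energies for $\eta_1\pm\eta_2$. Taking $\eta_1+\eta_2=1$, the examples of [LWW, PKW] show that the dimensions 7 and 8 cannot be raised.

Hypothesis (H2) cannot be dropped. Consider double wells that are radially nondecreasing at infinity and have finitely many minimal heteroclinics, all nondegenerate. If there are at least two, there is a minimizer in $\mathbb R^2$ with flat blow-down that is not one-dimensional [ABG, Sc, Sm]. In this class, therefore, Savin's theorem holds *if and only if* the minimal heteroclinic is unique.

Like Savin, we keep the pointwise limits in Theorem C.2.

**Method.** We run De Giorgi's harmonic approximation on an excess built from the Modica–Mortola calibration. Excess decay for diffuse energies was used in [W1] and, for a self-dual model, in [DHP]. As in [ABG, Sc, Fu], we view $u$ as a map from $\mathbb R^{n-1}$ into a space of profiles.

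The main point is that the excess on $B_R$ decays until it reaches $R^{-2-\beta}$, for some $\beta>0$. Below the level $R^{-2}$, a Pohozaev identity for the profile-valued map takes over, and this identity needs no Modica inequality. Degenerate heteroclinics are handled by a finite-dimensional reduction in the style of [Si] and a theorem of Valette [V].

## 2. The excess and the space of profiles

Write $d=n-1$ and $x=(y,t)\in\mathbb R^d\times\mathbb R$. Balls in $\mathbb R^n$ are denoted $B_r$, and balls in $\mathbb R^d$ are denoted $D_r$. The norm $\|\cdot\|$ is that of $L^2(\mathbb R)$.

Fix $r_0$ so small that the closed $r_0$-balls about the wells $a$ are disjoint, and on them $W(p)$ and $DW(p)\cdot(p-a)$ are comparable to $|p-a|^2$. Constants $c,C$ may depend on $n,W,r_0$ and on a bound $M$ for the maps considered. For bounded $p,p'$ and $s\in[0,1]$,
$$W(sp+(1-s)p')\le sW(p)+(1-s)W(p')+C|p-p'|^2.\tag{1}$$

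Let $\phi=d_W(a_-,\cdot)$. For a bounded $H^1$ map $u$ and $|\nu|\le1$, put
$$w=\phi\circ u,\qquad L_\nu(u)=e(u)-\nu\cdot\nabla w,\qquad \operatorname{Exc}(R,\nu)=R^{-d}\int_{B_R}L_\nu(u).$$
Since $|\partial_\nu w|\le\sqrt{2W(u)}\,|\partial_\nu u|$, we have $|\nabla w|\le e(u)$ and $0\le L_\nu\le2e(u)$. For unit vectors $\nu,\nu'$,
$$L_\nu\ge\tfrac12\big(|\nabla u|^2-|\partial_\nu u|^2\big),\qquad L_{\nu'}\le2L_\nu+|\nu-\nu'|^2e(u).\tag{2}$$
The second inequality follows from the identity $L_\nu=e(u)-|\nabla w|+\frac12|\nabla w|\,\big|\frac{\nabla w}{|\nabla w|}-\nu\big|^2$. Also $L_\nu(\gamma(x\cdot\nu))=0$ and $\|\gamma'\|^2=\sigma$.

On $X=\gamma+H^1(\mathbb R;\mathbb R^m)$ define
$$\mathcal W(v)=J(v)-\sigma\ge0,\qquad h(v)=\int_{\mathbb R}\big(1_{\{t>0\}}-\phi(v)/\sigma\big)\,dt.$$
Then $h(v(\cdot-s))=h(v)+s$, and we normalize $h(\gamma)=0$. Since $\sqrt W$ is locally Lipschitz, uniformly bounded profiles satisfy
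$$|h(v)-h(\tilde v)|\le C\big(J(v)^{1/2}+\|v-\tilde v\|\big)\|v-\tilde v\|.\tag{3}$$

**Lemma 1.** *If $\mathcal W(v_k)\to0$, then $\inf_s\|v_k-\gamma(\cdot-s)\|_{H^1}\to0$.*

*Proof.* We have $d_W(a_-,v_k(t))+d_W(v_k(t),a_+)\le J(v_k)$, so the $v_k$ are uniformly bounded. Translate so that $\phi(v_k(0))=\sigma/2$. A subsequence converges locally uniformly to some $v$ with $J(v)\le\sigma$.

The curve $v$ tends to wells at $\pm\infty$, and by (H1) these lie in $\{a_-,a_+\}$. The total variation of $\phi\circ v_k$ tends to its increment $\sigma$, so $\phi\circ v$ is nondecreasing. Hence $v(\pm\infty)=a_\pm$, and $v$ is a translate of $\gamma$.

No energy is lost, so $v_k'\to v'$ in $L^2$ and the tails of $v_k$ have uniformly small energy. On these tails $v_k$ is close to $a_\pm$, so $|v_k-a_\pm|^2\le CW(v_k)$. This gives $v_k-v\to0$ in $L^2$. ∎

We use the following result of Valette [V]; see also [VV, Theorem 1.4].

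**Lipschitz conic structure.** *Let $Y\ni0$ be subanalytic. For small $\varrho$ there is a norm-preserving Lipschitz homeomorphism $H$ from the cone over $Y\cap\{|x|=\varrho\}$ onto $Y\cap\{|x|\le\varrho\}$, such that $r_s(x)=H(sH^{-1}(x))$ is $Cs$-Lipschitz for $0\le s\le1$.*

In particular, $|r_sx|=s|x|$ and $|r_sx-r_{s'}x|\le C|s-s'||x|$.

**Lemma 2.** *There are $\kappa_0>0$, $\beta\in(0,1]$, a closed ball $P\subset\mathbb R^N$ centred at $0$, profiles $\Gamma_z\in X$ for $z\in P$ with $\Gamma_0=\gamma$, and maps $Z:X\to P$ and $\pi_s:P\to P$ for $0\le s\le1$, with the following properties. Put $f(z)=\mathcal W(\Gamma_z)$.*

1. *The map $(z,s)\mapsto\Gamma_z(\cdot-s)$ is Lipschitz for the $L^2$ and $L^\infty$ distances, and $|\Gamma_z-a_\pm|+|\Gamma_z'|\le C\exp(-c|t|)$ for $\pm t\ge0$.*
2. *$Z$ is Lipschitz for the $L^2$ distance. If $\mathcal W(v)\le\kappa_0$, then*
$$\|v-\Gamma_{Z(v)}(\cdot-h(v))\|^2+f(Z(v))\le C\,\mathcal W(v).$$
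3. *$|z|^2\le Cf(z)^\beta$.*
4. *$\pi_0=0$, $\pi_1=\mathrm{id}$, $f(\pi_sz)\le Cf(z)$, and $|\pi_sz-\pi_{s'}z'|\le C(|z-z'|+|s-s'||z|)$.*

*Proof.* The operator $\mathcal L\ge0$ has essential spectrum bounded away from $0$. Its kernel is spanned by $\gamma'$ and by orthonormal, exponentially decaying functions $\psi_1,\dots,\psi_N\perp\gamma'$. The second variation of $J$ is $H^1$-coercive on $Y_0=H^1\cap(\ker\mathcal L)^\perp$.

For small $z$, the implicit function theorem gives a critical point $G_z$ of $J$ on $\gamma+\sum z_j\psi_j+Y_0$. It is $C^1$ in $z$, with $G_0=\gamma$, and
$$J(G_z+\zeta)\ge J(G_z)+c\|\zeta\|^2\quad\text{for }\zeta\in Y_0\text{ small in }H^1.\tag{4}$$
The function $-G_z''+DW(G_z)$ lies in a bounded subset of $\ker\mathcal L$. So $b=|G_z-a_\pm|^2$ satisfies $b''\ge cb-C\exp(-c|t|)$ on the tails. This gives uniform exponential decay of $G_z-a_\pm$, and then of $G_z'$. Set $\Gamma_z=G_z(\cdot+h(G_z))$. Property 1 follows, using (3).

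In a fixed $L^2$ neighbourhood of the translates of $\gamma$, the nearest translate $\gamma(\cdot-s(v))$ is unique and satisfies $v(\cdot+s(v))-\gamma\perp\gamma'$. By the implicit function theorem, $s$ has bounded differential there. Put
$$Z_j(v)=\langle v-\gamma(\cdot-s(v)),\psi_j(\cdot-s(v))\rangle.$$
This map is bounded and has bounded differential. By Lemma 1, for small $\kappa_0$ the set $\{\mathcal W\le\kappa_0\}$ lies in a much smaller $H^1$ neighbourhood. So $Z$ is $L^2$-Lipschitz on that set, with values in any prescribed ball $P$. Extend it to a Lipschitz map $X\to P$.

If $\mathcal W(v)\le\kappa_0$ and $z=Z(v)$, then (4) gives
$$\|v-G_z(\cdot-s(v))\|^2+f(z)\le C\mathcal W(v).$$
By (3), also $|h(v)-h(G_z)-s(v)|^2\le C\mathcal W(v)$. This proves property 2.

If $N=0$, properties 3 and 4 are trivial with $\beta=1$. Otherwise $W$ is analytic. Since $H^1(\mathbb R)\subset L^\infty$, the functional $J$ is analytic near $\gamma$, and hence so are $G_z$ and $f$. If $f(z)=0$, then $G_z$ is a small translate of $\gamma$ by (H2), and $G_z-\gamma\perp\gamma'$ forces $z=0$. Property 3 is now Łojasiewicz's inequality for an analytic function with an isolated zero.

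For property 4, apply the conic structure theorem to the union of $\mathbb R^N\times\{0\}$ and the graph of $f$ over a small closed ball. These two sets meet only at $0$. So each path $s\mapsto r_sx$ stays in the set containing $x$. Take $P$ small and write
$$r_s(z,0)=(\pi_sz,0),\qquad r_s(z,f(z))=(z',f(z')).$$
The Lipschitz bound gives $|\pi_sz-z'|+f(z')\le Cf(z)$. As $f$ is Lipschitz, $f(\pi_sz)\le Cf(z)$. The other assertions are properties of $r_s$. ∎

## 3. Almost minimizers

For $0\le\omega\le1$, call $u$ **$\omega$-minimal** in a ball $B$ if
$$|u|,|\nabla u|\le M,\qquad|\Delta u-DW(u)|\le\omega,$$
and
$$E(u;B_r(x))\le E(v;B_r(x))+\omega r^d$$
whenever $B_r(x)\subset B$, $r\ge1$, and $v\in u+H^1_0(B_r(x))$ is bounded.

Such maps satisfy uniform interior $C^{1,1/2}$ bounds. Comparison with a map equal to a well on $B_{r-1}(x)$ gives
$$E(u;B_r(x))\le Cr^d.\tag{5}$$

**Lemma 3.** *Let $u$ be $\omega$-minimal in $B_{r'}$, with $r'\ge r+2$. For bounded $v\in H^1$ and $|\nu|\le1$,*
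$$\int_{B_r}L_\nu(u)\le\int_{B_{r'}}L_\nu(v)+\frac C{r'-r}\int_{B_{r'}\setminus B_r}\big(e(u)+e(v)+|u-v|^2\big)+\omega r'^d.$$

*Proof.* Choose a shell of unit width that carries at most the fraction $C/(r'-r)$ of the last integral. Interpolate linearly across it, from $v$ inside to $u$ outside, and use (1). The integral of $\nu\cdot\nabla w$ depends only on boundary values, so the minimality inequality holds with $L_\nu$ in place of $e$. Conclude with $0\le L_\nu\le2e$. ∎

**Lemma 4.** *For each $\tau>0$ there is $\kappa>0$ such that the following holds for $u$ that is $\kappa$-minimal in $B_R(x)$.*

1. *If $R\ge1$ and $E(u;B_R(x))\le\kappa R^d$, then $\operatorname{dist}(u(x),A)<\tau$.*
2. *If $R\ge1/\kappa$ and $\int_{B_R(x)}|u-a|\le\kappa R^n$ for some $a\in A$, then $|u(x)-a|<\tau$.*

*Proof.* (1) Let $E_r=E(u;B_r(x))$ and $\Theta(r)=r^{-d}E_r$. If $\Theta(r)$ is small, then for some well $a$ we have $|u-a|\le r_0/2$ on a fixed fraction of $B_r(x)$.

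Let $\zeta$ be a Lipschitz function equal to $0$ for $|p-a|\le r_0/2$ and to $1$ for $|p-a|\ge r_0$. Then $|\nabla(\zeta\circ u)|\le Ce(u)$. The Sobolev–Poincaré inequality for $\zeta\circ u$ gives
$$\int_{B_r(x)}|u-a|^2\le C\big(E_r+E_r^{n/d}\big).$$
For $r\ge4$, Lemma 3 with $v=a$ and $\nu=0$ yields
$$\Theta(r/2)\le C\big(r^{-1}+\Theta(r)^{1/d}\big)\Theta(r)+C\kappa.$$
So $\Theta(r/2)\le\frac12\Theta(r)+C\kappa$ as long as $\Theta(r)$ is small and $r$ exceeds a fixed constant. Iterating, we get $E_1\le C\kappa$. The gradient bound then makes $W(u(x))$ small.

(2) Lemma 3 and (5) give $E(u;B_{R/4}(x'))\le C\kappa R^d$ for $x'\in B_{R/2}(x)$. By part 1, for small $\kappa$ the map $u$ stays close to a single well on $B_{R/2}(x)$. By the $L^1$ bound that well is $a$. ∎

Call $u$ **$\nu$-polarized** in $B_R$ if $|u-a_\pm|\le r_0$ on $B_R\cap\{\pm x\cdot\nu\ge R/2\}$. Call $u$ **centred** if $\operatorname{dist}(u(0),A)\ge r_0$.

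**Lemma 5.** *Let $u_k$ be centred, $\omega_k$-minimal and $e_n$-polarized in $B_{R_k}$. Suppose $R_k\to\infty$, $\omega_k\to0$ and $\operatorname{Exc}(R_k,e_n)\to0$. Then, along a subsequence, there are $\tau_k\to0$ with $\tau_kR_k\ge1$ and*
$$|u_k-a_\pm|\le r_0\quad\text{on }B_{9R_k/10}\cap\{\pm t\ge\tau_kR_k\}.$$

*Proof.* By (5), the functions $d_W(a,u_k(R_k\,\cdot))$, $a\in A$, are bounded in $BV(B_1)$. So a subsequence of $u_k(R_k\,\cdot)$ converges in $L^1$ to a map $u_\infty:B_1\to A$. By (2), (5) and Cauchy–Schwarz, the $y$-derivatives of these functions tend to $0$ in $L^1$. Thus $u_\infty$ depends only on $t$, and it equals $a_\pm$ for $\pm t>1/2$.

Passing to the limit in $|\partial_td_W(a,u_k)|\le L_{e_n}(u_k)+\partial_t\phi(u_k)$ gives
$$|D_td_W(a,u_\infty)|\le D_t\phi(u_\infty).$$
So $\phi(u_\infty)$ is nondecreasing, and each $d_W(a,u_\infty)$ has total variation at most $\sigma$. By (H1), $u_\infty$ takes only the values $a_\pm$, with one jump at some $t_0$. By Lemma 4 the convergence is locally uniform off $\{t=t_0\}$. Centring forces $t_0=0$. ∎

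### Truncation

Let $u$ be $\omega$-minimal and $e_n$-polarized in $B_R$, with $R\ge100$. Put $T=2R/3$ and $\varsigma=\omega+\exp(-cR)$, where $c$ is small.

Wherever $|u-a_\pm|\le r_0$, we have $\Delta|u-a_\pm|^2\ge c|u-a_\pm|^2-C\omega^2$. A barrier and interior estimates give
$$|u-a_\pm|+|\nabla u|\le C\varsigma\quad\text{on the bands }D_{R/2}\times\{T\le\pm t\le T+1\}.$$
Let $\chi(t)$ be a smooth cutoff equal to $1$ for $|t|\le T$ and to $0$ for $|t|\ge T+1$. On $D_{R/2}\times\mathbb R$, define $\bar u=a_\pm+\chi\,(u-a_\pm)$ for $\pm t\ge0$.

For any map $V$ with slices in $X$, set
$$q_V(y)=\tfrac12\|\nabla_yV(y,\cdot)\|^2+\mathcal W(V(y,\cdot))=\int_{\mathbb R}L_{e_n}(V)\,dt,$$
and write $q=q_{\bar u}$. The function $q$ is continuous, and
$$\int_{D_{R/2}}q\le R^d\big(\operatorname{Exc}(R,e_n)+C\varsigma\big),\qquad|\Delta\bar u-DW(\bar u)|\le C\varsigma.\tag{6}$$

Suppose that $V$ is bounded, that $V=\bar u$ for $|y|\ge r$ with $r<R/2$, and that $|V-a_\pm|+|\partial_tV|\le C\varsigma$ on the bands. Then
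$$\int_{D_r}q\le(1+\varsigma)\int_{D_r}q_V+C\varsigma R^d.\tag{7}$$
To see this, compare $u$ with $v=u+\chi\,(V-\bar u)$. This map equals $V$ for $|t|\le T$, and it equals $u$ outside $D_r\times[-T-1,T+1]$. On the bands, $e(v)\le\frac{1+\varsigma}2|\nabla_yV|^2+C\varsigma$.

Finally, write $h(y)=h(\bar u(y,\cdot))$. Then $\int\nabla(\phi\circ\bar u)\,dt=\sigma(-\nabla h,1)$. For $p\in\mathbb R^d$ with $|p|\le1$, put $\nu_p=(-p,\sqrt{1-|p|^2})$. We obtain the exact identity
$$0\le\int_{\mathbb R}L_{\nu_p}(\bar u)\,dt=q-\sigma\,p\cdot\nabla h+\sigma\big(1-\sqrt{1-|p|^2}\big).\tag{8}$$
Optimizing in $p$ gives
$$\sigma\big(\sqrt{1+|\nabla h|^2}-1\big)\le q.\tag{9}$$

## 4. Decay of the excess

**Proposition 6.** *There are $\theta\in(0,\frac14)$, $C_0$ and $\delta_0\in(0,1)$ with the following property. Let $\delta\le\delta_0$ and $R^{-2-\beta}\le\delta^2$. Let $u$ be centred, $\delta^4$-minimal and $\nu$-polarized in $B_R$, with $\operatorname{Exc}(R,\nu)\le\delta^2$. Then for some unit vector $\nu'$ with $|\nu'-\nu|\le C_0\delta$, the map $u$ is $\nu'$-polarized in $B_{\theta R}$ and*
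$$\operatorname{Exc}(\theta R,\nu')\le\theta\delta^2.$$

*Proof.* Choose $C_0$ so that every harmonic $g$ with $\frac\sigma2\int_{D_{1/2}}|\nabla g|^2\le1$ satisfies
$$|\nabla g(0)|\le\frac{C_0}2,\qquad\frac\sigma2\int_{D_\theta}|\nabla g-\nabla g(0)|^2\le C_0\theta^{d+2}\quad\text{for }\theta\le\tfrac14.\tag{10}$$
Fix $\theta<\frac14$ with $C_0\theta<1$.

Suppose the conclusion fails along a sequence with $\delta_k\to0$. Then $R_k\to\infty$. We rotate so that $\nu=e_n$, pass to subsequences freely, and mostly omit the index $k$. Note that $\varsigma=o(\delta^2)$.

Let $\tau\to0$ be given by Lemma 5. For $\pm t\ge\tau R$, both $|\bar u-a_\pm|^2$ and $|\phi(\bar u)-\phi(a_\pm)|$ are at most $CW(\bar u)$. Therefore
$$\|\bar u(y,\cdot)-\gamma\|^2+|h(y)|\le C\big(\tau R+q(y)\big).\tag{11}$$

**Step 1: Lipschitz approximation.** Let $z(y)=Z(\bar u(y,\cdot))$. Then $|\nabla z|^2\le Cq$. By (9), $|\nabla h|\le C(1+q)$, and $|\nabla h|^2\le Cq$ where $q\le\kappa_0$.

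Let $G\subset D_{R/2}$ be the set where the maximal function of $q1_{D_{R/2}}$ is at most $\kappa_0$. Then $q\le\kappa_0$ on $G$, and
$$|D_{R/2}\setminus G|\le C\delta^2R^d.$$
Difference quotients are bounded by the maximal function of the gradient, so $(h,z)$ is $C$-Lipschitz on $G$. By (11), its restriction to $G$ extends to a $C$-Lipschitz map
$$(\tilde h,\tilde z):D_{R/2}\to[-C\tau R,C\tau R]\times P.$$
Put
$$U(y,t)=\Gamma_{\tilde z(y)}(t-\tilde h(y)),\qquad Q=q+|\nabla\tilde h|^2+|\nabla\tilde z|^2+f(\tilde z).$$
Almost everywhere on $G$, Lemma 2 gives $Q+\|\bar u-U\|^2\le Cq$. Off $G$ we have $Q\le q+C$, and $\|\bar u-U\|^2\le C(\tau R+q)$ by (11). Hence
$$\int_{D_{R/2}}Q\le C\delta^2R^d,\qquad\int_{D_{R/2}}\|\bar u-U\|^2\le C\tau\delta^2R^{d+1}.\tag{12}$$
By Lemma 2.3, Jensen's inequality and the hypothesis on $R$,
$$R^{-2}\int_{D_{R/2}}|\tilde z|^2\le C\delta^{\frac4{2+\beta}+2\beta}R^d=o(\delta^2R^d).\tag{13}$$

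**Step 2: the limit.** Let $c_k$ be the mean of $\tilde h$. On $D_{1/2}$ we may assume
$$g_k:=\frac{\tilde h(R\,\cdot)-c_k}{\delta R}\rightharpoonup g\ \text{ in }H^1,\qquad\delta^{-2}q(R\,\cdot)\rightharpoonup\mu,\qquad\delta^{-2}Q(R\,\cdot)\rightharpoonup\mathfrak m.$$
Here $\mu$ and $\mathfrak m$ are finite measures, $\mu$ has mass at most $1$, and $|\nabla g|^2dy\le\mathfrak m$. Moreover
$$\int_{D_{R/2}}|\nabla h-\nabla\tilde h|\le C\int_{D_{R/2}\setminus G}(1+q)\le C\delta^2R^d.$$
So $\delta^{-1}(\nabla h)(R\,\cdot)\rightharpoonup\nabla g$ in $L^1$.

Use (8) with $\delta p$ in place of $p$, and divide by $\delta^2$. In the limit, $\mu\ge\sigma(p\cdot\nabla g-\frac12|p|^2)\,dy$ for every $p\in\mathbb R^d$. Thus
$$\mu\ge\tfrac\sigma2|\nabla g|^2dy.\tag{14}$$

**Step 3: $g$ is harmonic and equality holds in (14).** Take $0<\rho<\rho_1<\rho_2<\frac12$ with $\mathfrak m(\partial D_\rho)=0$. Let $\hat g$ be $g$ with its values in $D_\rho$ replaced by the harmonic extension. Let $\zeta$ be a cutoff equal to $0$ on $D_\rho$ and to $1$ outside $D_{\rho_1}$.

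Define $\hat h(R\,\cdot)$ to be $c_k+\delta R\,(\hat g+\zeta(g_k-g))$, truncated at the levels $\pm R/4$. Put
$$\hat z(y)=\pi_{\zeta(y/R)}\tilde z(y),\qquad\hat U(y,t)=\Gamma_{\hat z(y)}(t-\hat h(y)).$$
For $|y|\ge\rho_1R$ we have $\hat U=U$. For $|y|<\rho R$ we have $\hat U=\gamma(t-\hat h)$, so $q_{\hat U}=\frac\sigma2|\nabla\hat h|^2$ there. Everywhere, Lemma 2 gives
$$q_{\hat U}\le C\big(|\nabla\hat h|^2+Q+\|\nabla\zeta\|_\infty^2R^{-2}|\tilde z|^2\big).$$
Since $g_k\to g$ in $L^2$, (13) yields
$$\limsup\frac1{\delta^2R^d}\int_{D_{\rho_2R}}q_{\hat U}\le\frac\sigma2\int_{D_\rho}|\nabla\hat g|^2+C\,\mathfrak m(\overline D_{\rho_2}\setminus D_\rho).$$
The constant $C$ does not depend on $\rho,\rho_1,\rho_2$.

It remains to pass from $U$ to $\bar u$. By (12), there is an annulus $\mathcal S\subset D_{\rho_2R}\setminus D_{\rho_1R}$ of *unit* width with
$$\int_{\mathcal S}\|\bar u-U\|^2\le\frac{C\tau}{\rho_2-\rho_1}\,\delta^2R^d=o(\delta^2R^d).$$
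Let $V$ equal $\hat U$ inside this annulus and $\bar u$ outside it, with linear interpolation in $|y|$ across it. By (1),
$$q_V\le C\big(q+q_U+\|\bar u-U\|^2\big)\le C\big(Q+\|\bar u-U\|^2\big)\quad\text{on }\mathcal S.$$
Because $|\hat h|\le R/4$, Lemma 2.1 shows that $V$ is admissible in (7) with $r=\rho_2R$. Therefore
$$\mu(D_\rho)\le\frac\sigma2\int_{D_\rho}|\nabla\hat g|^2+C\,\mathfrak m(\overline D_{\rho_2}\setminus D_\rho).$$
Let $\rho_2\downarrow\rho$ and compare with (14). We get $g=\hat g$ and $\mu=\frac\sigma2|\nabla g|^2dy$ on $D_\rho$. Letting $\rho\uparrow\frac12$ proves the claim.

**Step 4: tilting.** Put $p=\nabla g(0)$ and $\nu'=\nu_{\delta p}$. For large $k$ we have $|\nu'-e_n|\le C_0\delta$, and by Lemma 5 the map $u$ is $\nu'$-polarized in $B_{\theta R}$. Since $u=\bar u$ on that ball, (8), Step 3 and (10) give
$$\limsup\frac{\operatorname{Exc}(\theta R,\nu')}{\delta^2}\le\theta^{-d}\,\frac\sigma2\int_{D_\theta}|\nabla g-p|^2\le C_0\theta^2<\theta.$$
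This is a contradiction. ∎

## 5. Down to the unit scale

**Lemma 7.** *Let $u$ be $\omega$-minimal and $e_n$-polarized in $B_R$, with $R\ge100$. For $0<r\le R/2$,*
$$r^2\operatorname{Exc}(r,e_n)\le r^{2-d}\int_{D_r}q\le C\big(R^2\operatorname{Exc}(R,e_n)+R^4\varsigma\big).$$

*Proof.* The first inequality holds because $L_{e_n}\ge0$ and $u=\bar u$ on $B_r$.

Multiply $\Delta\bar u-DW(\bar u)$ by $y\cdot\nabla_y\bar u$ and integrate over $D_r\times\mathbb R$. By (6),
$$r\int_{\partial D_r}q=d\int_{D_r}q-\int_{D_r}\|\nabla_y\bar u\|^2+r\int_{\partial D_r}\|\partial_{|y|}\bar u\|^2+O(\varsigma Rr^{d+1}).$$
Since $\mathcal W\ge0$, we have $\|\nabla_y\bar u\|^2\le2q$. Hence
$$\frac{\mathrm d}{\mathrm dr}\Big(r^{2-d}\int_{D_r}q\Big)\ge-C\varsigma Rr^2.$$
Integrate up to $R/2$ and use (6). ∎

**Proposition 8.** *There is $\kappa_*>0$ with the following property. Let $R\ge1/\kappa_*$. Let $u$ be centred and $\kappa_*(r/R)^{1/2}$-minimal in $B_r$ for all $1\le r\le2R$, and suppose $\int_{B_{2R}}|u-a^\nu|\le\kappa_*R^n$. Then there is a unit vector $\nu_*$ with $|\nu_*-\nu|\le\frac14$ and*
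$$\operatorname{Exc}(r,\nu_*)\le C(r/R)^{\beta/13}\qquad\text{for }1\le r\le R.\tag{15}$$
*Any sequence of such maps with $R\to\infty$ has a subsequence converging in $C^1_{loc}$ to a planar wall with direction $\lim\nu_*$.*

*Proof.* Fix $\delta\le\delta_0$ with $C_0\delta\sum_{i\ge0}\theta^{i/8}\le\frac14$, and take $\kappa_*\le\delta^4$ small. Lemma 3 with $v=\gamma(x\cdot\nu)$ gives $\operatorname{Exc}(R,\nu)\le\delta^2$. Lemma 4.2 shows that $u$ is $\nu$-polarized in $B_R$.

Put $R_i=\theta^iR$ and $\delta_i=\theta^{i/8}\delta$. Then $u$ is $\delta_i^4$-minimal in $B_{R_i}$. Let $j$ be the first index with $\delta_j^2<R_j^{-2-\beta}$. As $R$ is large, $j\ge1$. Proposition 6 gives vectors $\nu_0=\nu,\nu_1,\dots,\nu_j$ such that $u$ is $\nu_i$-polarized in $B_{R_i}$ and
$$\operatorname{Exc}(R_i,\nu_i)\le\delta_i^2,\qquad|\nu_{i+1}-\nu_i|\le C_0\delta_i.$$
Set $\nu_*=\nu_j$ and $S=R_j$. By (2) and (5), $\operatorname{Exc}(r,\nu_*)\le C(r/R)^{1/4}$ for $S/2\le r\le R$.

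The inequality $\delta_{j-1}^2\ge R_{j-1}^{-2-\beta}$ gives $S\ge\theta R^{1/13}$. At scale $S$, the excess is at most $S^{-2-\beta}$ and $\omega\le S^{-4-2\beta}$. Lemma 7, applied in $B_S$ with direction $\nu_*$, yields
$$r^2\operatorname{Exc}(r,\nu_*)\le r^{2-d}\int_{D_r}q\le CS^{-\beta}\le CR^{-\beta/13}\qquad\text{for }r\le S/2.\tag{16}$$
This proves (15).

Now let $R\to\infty$. By (2) and (15), any $C^1_{loc}$ limit depends only on the coordinate in direction $\lim\nu_*$. By (16) with $r=1$, some slice $\bar u(y,\cdot)$ with $|y|<1$ has $\mathcal W\to0$. This slice agrees with $u$ for $|t|\le2S/3$, and $S\to\infty$. By Lemma 1, the limiting profile is a locally uniform limit of translates of $\gamma$. It is centred, so it is itself a translate of $\gamma$. ∎

## 6. Proofs of Theorems A and B

**Proof of Theorem A.** An entire minimizer is $0$-minimal in every ball.

In part 1, $u$ comes close to both $a_-$ and $a_+$. So we can translate it to be centred, which does not change the blow-down. Apply Proposition 8 to the constant sequence $u$ with radii $R_k$.

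For part 2, (5) and $BV$ compactness give $R_k\to\infty$ and a set $F$ with $u(R_k\,\cdot)\to a_+1_F+a_-1_{F^c}$ in $L^1_{loc}$.

The set $F$ minimizes perimeter. Indeed, let $F'\triangle F\Subset B_\rho$ and $\rho'>\rho$. Apply Lemma 3 with $\nu=0$ and radii $\rho R_k$, $\rho'R_k$, taking for $v$ a bounded recovery sequence for $F'$ [Ba]. This gives $\operatorname{Per}(F;B_\rho)\le\operatorname{Per}(F';\overline B_{\rho'})$. Now let $\rho'\downarrow\rho$, for generic $\rho$.

For $n\le7$, Simons' theorem [Gi] shows that $F$ is empty, all of $\mathbb R^n$, or a half-space. In the first two cases $u$ is constant by Lemma 4.2. In the last case part 1 applies. ∎

Call $(u_\varepsilon)$ an **almost minimizing family** in $\Omega$ if each compact subset has a constant $\Lambda$ with the following property. For small $\varepsilon$ and each $x$ in that subset, there is $\ell\in[\varepsilon/\Lambda,\Lambda\varepsilon]$ such that $u_\varepsilon(x+\ell\,\cdot)$ is $\Lambda(\varepsilon r)^{1/2}$-minimal in $B_r$ for $1\le r\le1/(\Lambda^2\varepsilon)$, with $M=\Lambda$. Uniformly bounded local minimizers have this property with $\ell=\varepsilon$.

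**Proof of Theorem B.** Take $r_0$ so small that $\Phi\ne0$ within distance $r_0$ of $A$. By Lemma 4.2, $u_\varepsilon\to a_\pm$ locally uniformly off $\Sigma$. So $\Sigma_\varepsilon$ accumulates in $\Omega$ only on $\Sigma$.

Fix $x_0\in\Sigma$, and let $\nu_0$ be the normal there pointing into $F$. Choose a small $\bar r>0$, and then a sufficiently small neighbourhood of $x_0$. For small $\varepsilon$ and every $x\in\Sigma_\varepsilon$ in this neighbourhood, $u^x=u_\varepsilon(x+\ell\,\cdot)$ satisfies the hypotheses of Proposition 8 with $R=\bar r/\ell$ and $\nu=\nu_0$. Let $\nu(x)$ be the resulting direction.

The last assertion of Proposition 8 and the hypothesis on $\Phi$ give $\partial_{\nu(x)}(\Phi\circ u^x)(0)\ge c$. By (2), (15) and interpolation with the $C^{1,1/2}$ bound, the derivatives of $u^x$ at $0$ orthogonal to $\nu(x)$ are $O(\varepsilon^{\alpha'})$, where $\alpha'=\beta/(26(n+1))$. So $\Sigma_\varepsilon$ is a regular level set, and its unit normal $\mathbf n$ satisfies
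$$|\mathbf n(x)-\nu(x)|\le C\varepsilon^{\alpha'}.$$
In particular $\mathbf n\cdot\nu_0\ge\frac12$. Near $x_0$, each line in direction $\nu_0$ therefore crosses $\Sigma_\varepsilon$ exactly once. So $\Sigma_\varepsilon$ is a single Lipschitz graph.

Take $x,x'$ on this graph. Put $\varrho=|x-x'|+\Lambda\varepsilon$, which we may assume small, and $w=\phi\circ u_\varepsilon$. Apply (15) on $B_\varrho(x)$ and on $B_{2\varrho}(x')$. This gives
$$\tfrac14|\nu(x)-\nu(x')|^2\int_{B_\varrho(x)}|\nabla w|\le\int_{B_\varrho(x)}\Big(2|\nabla w|-(\nu(x)+\nu(x'))\cdot\nabla w\Big)\le C\varrho^{d+\beta/13}.$$
In rescaled variables $|\nabla w|\ge e-L_{\nu(x)}$. So Lemma 4.1 and (15) give $\int_{B_\varrho(x)}|\nabla w|\ge c\varrho^d$. Hence
$$|\mathbf n(x)-\mathbf n(x')|\le C(|x-x'|+\varepsilon)^{\alpha'}.$$
If $|x-x'|\ge\varepsilon^2$, this is at most $C|x-x'|^{\alpha'/2}$. If $|x-x'|\le\varepsilon^2$, the $C^{1,1/2}$ bound gives instead
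$$|\mathbf n(x)-\mathbf n(x')|\le C(|x-x'|/\varepsilon)^{1/2}\le C|x-x'|^{1/4}.$$
So the graphs are bounded in $C^{1,\alpha'/2}$. They converge uniformly to $\Sigma$, and hence in $C^1$. ∎

## 7. Binary condensates

In the variable $(\sqrt2\eta_1,\sqrt2\lambda\eta_2)$, the energy of (GP) has the form $E$ with a polynomial potential. So (H3) holds. We keep writing points in the coordinates $\eta$.

The wells $(\pm1,0)$ and $(0,\pm1)$ are nondegenerate because $K>1$. Take $a_-=(0,1)$ and $a_+=(1,0)$. By reflection, each of the other two wells is at distance $\sigma$ from one of $a_\pm$. This gives (H1).

Write $p\succeq p'$ if $p_1\ge p_1'$ and $p_2\le p_2'$. If $p\succeq p'$ are positive solutions of (GP), then each of $\zeta=p_1-p_1'$ and $\zeta=p_2'-p_2$ satisfies $\Delta\zeta\le C\zeta$ locally. The strong maximum principle gives:

(∗) *On a connected open set, each of these two differences is positive or identically zero.*

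**Verification of (H2).** Existence is proved in [GM]. For known uniqueness results see [AS, FSS]. Here is a short proof for all $\lambda$.

If $v$ minimizes $J$, so does $(|v_1|,|v_2|)$. By ODE uniqueness its components cannot vanish, so $v_1,v_2>0$. Let $v,\tilde v$ be minimizers with $v_i(0)=\tilde v_i(0)$ for one index $i$. Let $p$ and $p'$ be their pointwise supremum and infimum for the order $\succeq$. The only coupling term in the energy is $K\eta_1^2\eta_2^2$, so
$$J(p)+J(p')\le J(v)+J(\tilde v).$$
Thus $p$ and $p'$ are minimizers, and (∗) gives $v_i\equiv\tilde v_i$. The $i$-th equation then gives $v\equiv\tilde v$.

This proves (H2). Applied to translates, it also shows that both components of $\gamma$ are injective. So $\gamma_1'\ge0\ge\gamma_2'$. By equipartition $\gamma'\ne0$, and hence $\Phi=\eta_1-\eta_2$ is admissible in Theorem B.

**Proof of Theorem C.** Part 1 follows from Theorem A.2.

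For part 2, note that $0<\eta_i<1$. We first show by sliding that $\eta$ is a minimizer, as is known in the scalar case [AAC, Sa]. Let $v$ minimize the energy in a ball $B$ with boundary data $\eta$. Replacing $v_i$ by $\min(|v_i|,1)$ does not increase the energy. The strong maximum principle then gives $0<v_i<1$ on $\overline B$.

By Dini's theorem, $\eta(\cdot+se_n)\succeq v$ on $\overline B$ for large $s$. For every $s>0$ both inequalities are strict on $\partial B$. So (∗) allows us to decrease $s$ to $0$, and $\eta\succeq v$. In the same way $v\succeq\eta$. Hence $\eta$ is a minimizer.

This settles $n\le7$. Let $n=8$. As in Section 6, a blow-down of $\eta$ is a perimeter minimizer $F$. It is nontrivial by Lemma 4.2, and $1_F$ is monotone in $x_n$. A tangent cone of $F$ at infinity has the same properties, and by a diagonal argument it is also a blow-down of $\eta$.

The link of this cone is a smooth minimal hypersurface of $S^7$ [Gi], connected by Frankel's theorem. The normal component $\nu_n\ge0$ satisfies $\Delta\nu_n+|\mathrm{II}|^2\nu_n=0$ on the link. If $\nu_n>0$, integration gives $\mathrm{II}=0$. Otherwise $\nu_n\equiv0$, and the cone is a cylinder over a minimizing cone in $\mathbb R^7$. In both cases it is a half-space, and Theorem A.1 applies. ∎

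**Proof of Theorem D.** In the box put $\rho=1$ and $\xi=0$. In the trap put $\lambda=1$, and let $\sqrt\rho$ be the one-component ground state of mass $\alpha_1+\alpha_2$. On compact subsets of $\Omega$ we have $\rho\ge c$ and $\|\rho\|_{C^1}\le C$, uniformly in $\varepsilon$ [IM].

By [GM, Sections 3–4], $u=\eta^\varepsilon/\sqrt\rho$ minimizes
$$\mathcal E(u)=\int\varepsilon\rho\big(|\nabla u_1|^2+\lambda^2|\nabla u_2|^2\big)+\frac{\rho^2}\varepsilon W_K(u)+\frac\xi2\rho^2u_2^4$$
with the masses $m_i=\int\rho u_i^2$ prescribed. Also $\mathcal E(u)\le C$, and $u\to(1_F,1_{\Omega\setminus F})$ in $L^2_{loc}(\Omega)$. By Theorem B it suffices to show that these maps form an almost minimizing family. All estimates below are local in $\Omega$.

*The equation.* The energy bound gives $\||u|^2-1\|_{L^2}\le C\varepsilon^{1/2}$. Testing the $i$-th Euler–Lagrange equation with a cutoff times $u_i$ shows that the Lagrange multipliers are $O(\varepsilon^{-1/2})$. Hence
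$$\varepsilon^2\operatorname{div}(\rho\nabla u_i)\ge cu_i^3-Cu_i.$$
The Keller–Osserman bound gives $|u|\le C$, and then $|\nabla u|\le C/\varepsilon$. With $\ell=\varepsilon/\sqrt{\rho(x)}$, the map $u(x+\ell\,\cdot)$ solves (GP) in $B_r$ up to an error $O(\varepsilon^{1/2}+\varepsilon r)$, as required.

*Removing the constraints.* Let $B$ be a ball of small radius $r\ge c\varepsilon$. Let $v=u$ outside $B$, with $\mathcal E(v;B)\le\mathcal E(u;B)$. Put
$$b=r^2+r\,\mathcal E(u;B)^{1/2}\le Cr.$$
Cauchy–Schwarz gives $\int_B\big(\big||u|^2-1\big|+\big||v|^2-1\big|\big)\le C\varepsilon^{1/2}b$. So replacing $u$ by $v$ changes $m_1$ by $O(b)$ and changes $m_1+m_2$ by $O(\varepsilon^{1/2}b)$.

Fix in advance two balls centred on $\Sigma$ with disjoint closures in $\Omega$. The small ball $B$ misses one of them, say $B'$. We restore the masses inside $B'$ in two steps.

First, transport $v$ by the flow of a fixed vector field in $C_c^\infty(B')$ whose normal component on $\Sigma$ is nonnegative and not identically zero. Since $u_1^2\to1_F$, the derivative of $m_1$ along the flow is bounded away from zero for small times. A time $O(b)$ therefore restores $m_1$, at an energy cost $O(b)$. The flow preserves $\int_{B'}\rho$, so it changes $m_1+m_2$ only by $O(b)\int_{B'}\big||u|^2-1\big|=O(\varepsilon^{1/2}b)$.

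Second, multiply the second component by $1+s\zeta$, with a fixed nonzero $0\le\zeta\in C_c^\infty(B'\setminus\overline F)$. Some $s=O(\varepsilon^{1/2}b)$ restores $m_2$. The cost is $O(|s|\varepsilon^{-1/2}+s^2\varepsilon^{-1})=O(b)$.

Minimality of $u$ now gives
$$\mathcal E(u;B)\le\mathcal E(v;B)+Cb$$
for every $v$ equal to $u$ outside $B$. Taking $v$ equal to a well off a boundary layer of width comparable to $\varepsilon$ yields $\mathcal E(u;B)\le Cr$. Hence $b\le Cr^{3/2}$.

If $B\subset B_{r'}(x)$, freezing $\rho$ at $x$ and dropping the $\xi$ term adds an error of at most $Cr'r$. The total error is at most $Cr'^{1/2}r$. After rescaling by $\ell$, this is the required almost minimality. ∎
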